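\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fD}{\mathfrak D}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
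\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\ev}{ev}

\title{Newton polygons of $p$-rank at least $g-g^{1-\varepsilon}$ occur for smooth curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pries proved that every symmetric Newton polygon in dimension $g$ with $p$-rank at least $g-4$ occurs for a smooth curve. We replace $g-4$ by $g-g^{1-\varepsilon}$, for every prime $p$, every $\varepsilon>0$, and all sufficiently large $g$. There is no condition on the slopes or their denominators. The corresponding strata of $\cA_g$ reach codimension of order $g^{2-2\varepsilon}$. The method uses covers of $p$-power degree to copy a $p$-divisible group many times and then to merge the copies.

\noindent MSC20: primary 11G20, 14H10, 14H40; secondary 14H30, 14L05.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. A symmetric Newton polygon in dimension $g$ \emph{occurs on $\cM_g$} if it belongs to the Jacobian of a smooth connected projective curve of genus $g$ over $\overline{\FF}_p$. Building on work of Faber and van der Geer \cite{FvdG} and of Achter and Pries \cite{AP}, Pries proved that, for $g\ge4$, this holds for every polygon of $p$-rank at least $g-4$ \cite{Pries}.

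Her proof shows that the intersection of the Torelli locus with a Newton stratum is too large to lie in the boundary. Such a count needs the codimension of the stratum to be at most $3g-3$. The polygon $ord^{g-n}\oplus ss^n$ has codimension greater than $n^2/4$. So no argument that relies on the expected dimension in $\cM_g$ can treat all polygons of $p$-rank $g-n$ once $n>\sqrt{12g}$.

Particular polygons of larger codimension are known to occur. They include the supersingular polygons for $p=2$ \cite{GV}, and those obtained from cyclic covers by Li, Mantovan, Pries, and Tang \cite{LMPT}, Kramer-Miller \cite{KM}, and Schmidt \cite{Schmidt}. In these constructions the slopes are dictated by the cover. The main result of this paper allows arbitrary slopes.

\begin{theorem}\label{Tintro}
See Theorem~\ref{Tmain}. For every prime $p$ and every $\varepsilon>0$ there is a constant $C=C(p,\varepsilon)$ with the following property. If $n\ge1$ and $g\ge Cn^{1+\varepsilon}$, then every symmetric Newton polygon in dimension $g$ with $p$-rank at least $g-n$ occurs on $\cM_g$.

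In particular, for $g$ sufficiently large, every symmetric Newton polygon with $p$-rank at least $g-g^{1-\varepsilon}$ occurs on $\cM_g$.
\end{theorem}

Oort conjectured that $\xi_1\oplus\xi_2$ occurs whenever $\xi_1$ and $\xi_2$ do \cite[Conjecture~8.5.7]{OortProb}. The theorem gives this up to an ordinary summand of almost linear size.

\begin{corollary}
If $\xi_1,\xi_2$ are symmetric Newton polygons in dimensions $g_1,g_2$, then $\xi_1\oplus\xi_2\oplus ord^e$ occurs on $\cM_{g_1+g_2+e}$ for every $e\ge C(g_1+g_2)^{1+\varepsilon}$.
\end{corollary}

We do not prove the theorem with $n^{1+\varepsilon}$ replaced by $n$, and it gives nothing new in small genus; see Remark~\ref{Rlimits}.

The method starts from two known facts. First, in a cover of degree divisible by $p$, the $p$-torsion of the Jacobian of the base reappears in the Prym variety. Mumford's description of the $2$-torsion of a Prym variety \cite{Mumford} is an instance. Second, Oort's minimal $p$-divisible groups are determined by their $p$-torsion \cite{OortMin}. Combining quantitative forms of these facts, we \emph{copy} a nearly minimal $p$-divisible group $m$ times while multiplying the genus by little more than $m$. We then \emph{merge} the copies into a nearly minimal group with a prescribed nearby polygon. Most of the conditions needed for this are forced by a congruence. The others are solved by smoothing nodes, with a dimension count in the spirit of \cite{Pries}. After $K$ repetitions, a polygon of size $m^K$ is realized in genus at most $m^{K+33}$.

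Section~\ref{Slocal} treats merging for Dieudonn\'e modules, by a variant of Oort's Cayley--Hamilton method \cite{OortCH}. Section~\ref{Scovers} realizes both operations on curves. Section~\ref{Sapp} contains the proof of the theorem.

\section{Notation and background}

Let $k$ be an algebraically closed field of characteristic $p$, let $W=W(k)$, and let $\sigma$ be its Frobenius. We enlarge $k$ whenever convenient. This is harmless, because the Newton strata of $\cM_g$ are locally closed and defined over $\FF_p$. Curves are connected unless stated otherwise.

\subsection{Dieudonn\'e modules and Newton polygons}

A \emph{polygon} is the multiset of slopes of $F$ on a Dieudonn\'e module; it need not be symmetric. We write $\eta^s$ for the sum of $s$ copies of $\eta$. The polygons $ord$ and $ss$ have slopes $\{0,1\}$ and $\{1/2,1/2\}$. The \emph{local-local part} of a module or polygon is the summand with slopes in $(0,1)$. For a smooth curve $X$, let $M(X)$ be the local-local part of $H^1_{\rm cris}(X/W)$.

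For a polygon $\eta$, summing over slopes with multiplicity, put
\[
\delta_\eta(\lambda)=\sum_{\mu\in\eta}\bigl(\min(\lambda,\mu)-\lambda\mu\bigr),\qquad 0\le\lambda\le1 .
\]
This function is concave, vanishes at $0$ and $1$, and determines the local-local part of $\eta$. Suppose $\eta$ is local-local. Put $c(\eta)=\sum(1-\mu)=\delta_\eta'(0)$ and $d(\eta)=\sum\mu=-\delta'_\eta(1)$. Draw the convex lattice path from $(c(\eta),0)$ to $(0,d(\eta))$ that has an edge $n_\mu(\mu-1,\mu)$ for each slope $\mu$ of multiplicity $n_\mu$. Let $\cP_\eta$ be the part of the first quadrant on or above this path. Then
\[
\delta_\eta(\lambda)=\min\{\lambda x+(1-\lambda)y:(x,y)\in\cP_\eta\}.
\]
The polygon $\eta$ is an $s$-th power exactly when the vertices of $\cP_\eta$ lie in $s\ZZ^2$. The \emph{steepness} of a slope $\mu$ is $\mu/(1-\mu)$.

For $h\ge1$, let $Z_h$ be the unique Dieudonn\'e module of rank $h+1$ and slope $h/(h+1)$. Its function $\delta$ is $\min(\lambda,h(1-\lambda))$.

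\subsection{Minimal lattices}

Let $N=\bigoplus N_\lambda$ be an isocrystal. A discrete valuation $\nu$ on $N$, compatible with the $p$-adic valuation of scalars, is \emph{split} if the $N_\lambda$ are orthogonal and $\nu(Fx)=\nu(x)+\lambda$ on $N_\lambda$. A lattice $\{\nu\ge0\}$ with $\nu$ split is \emph{minimal}. Any two minimal lattices of $N$ differ by an automorphism of $N$; see \cite[Section~5]{dJO} and \cite[Section~5]{LNV}. The \emph{minimal height} \cite{NV} of a Dieudonn\'e module $M$ is the least $e$ such that $p^e\Lambda\subset M\subset\Lambda$ for some minimal lattice $\Lambda$. Passing to the local-local part does not increase it.

The next lemma is a version in families of the standard bounds in terms of minimal height \cite{NV,LNV}.

\begin{lemma}\label{Lrigid}
Suppose $p^e\Lambda\subset M\subset\Lambda$ with $\Lambda$ minimal. Let $A$ be a perfect strictly henselian local $k$-algebra, and let $u\in1+p^n\End(M)\otimes W(A)$ with $n\ge e+1$. Then $uF=\gamma F\gamma^{-1}$ for an automorphism $\gamma$ of $\Lambda\otimes W(A)$. If $n\ge2e+1$, then $\gamma$ can be chosen to be an automorphism of $M\otimes W(A)$ as well.
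\end{lemma}

\begin{proof}
Give endomorphisms the operator valuation. Then $c:=\nu(u-1)>n-e-1\ge0$. The map $\phi(Y)=FYF^{-1}$ shifts valuations on $\Hom(N_\lambda,N_\mu)$ by $\mu-\lambda$. We can solve $Y-\phi(Y)=u-1$ with $\nu(Y),\nu(\phi Y)\ge c$. For $\mu\ne\lambda$, use a geometric series in $\phi$ or $\phi^{-1}$. For $\mu=\lambda$, solve successive finite \'etale Artin--Schreier systems over $A$. Replacing $u$ by $(1+Y)^{-1}u\phi(1+Y)$ at least doubles $c$. In the limit we obtain $\gamma$ with $\nu(\gamma-1)>n-e-1$, which gives both claims.
\end{proof}

\subsection{Deformations}\label{Sdef}

Let $O$ be a complete local Noetherian $k$-algebra with residue field $k$, and let $M$ be local-local. An automorphism $u$ of $M\otimes W(O)$ which is $1$ at the closed point defines a display with Frobenius $uF$. Hence it defines a deformation of the $p$-divisible group, functorially in $(M,u)$ \cite{Zink}. The tangent space of the deformation functor is $\Hom(\omega,(M/pM)/\omega)$, where $\omega$ is the Hodge subspace. The tangent vector of $u=1+[a]X$ is the class of $X$, up to sign. Over an algebraically closed field, the isomorphism class of $(M,uF)$ depends only on $u$ modulo a power of $p$ bounded in terms of the rank \cite{LNV}.

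\begin{definition}
Let $B,Z$ be Dieudonn\'e modules and let $\kappa\ge1$. A \emph{$\kappa$-deformation of $(B,Z)$} is a module $(B\oplus Z,vF)$ over an algebraically closed extension of $k$, where $v$ is an automorphism such that:
\begin{enumerate}
\item $v\equiv1_B\oplus v_Z \bmod p^\kappa$ for some automorphism $v_Z$ of $Z$;
\item for every $n$, the Zariski closure of $v\bmod p^n$ in the $k$-variety $\GL((B\oplus Z)/p^n)$ contains $1$.
\end{enumerate}
\end{definition}

We use three properties of this notion.

First, $\kappa$-deformations can be performed in succession, by multiplying the automorphisms. Thus we may deform $Z$ beforehand. Also, if $B'$ is the local-local part of a $\kappa$-deformation of $(B,Z)$, then a $\kappa$-deformation of $(B',Z')$ gives one of $(B,Z\oplus Z')$ with the same local-local part. An unused summand of $Z$ can be deformed to have only the slopes $0$ and $1$.

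Second, after enlarging $k$, a $\kappa$-deformation is geometrically the generic fiber of a family $v$ over $k[[\tau]]$ with $v(0)=1$ which satisfies (1) in $W_\kappa(k[[\tau]])$. To see this, take $n$ large and dominate the local ring at $1$ of the closure in (2) by a discrete valuation ring.

Third, suppose $F'$ is a Frobenius on $B\oplus Z$ over a perfect local domain, equal to $F$ at the closed point. Suppose $F'\equiv F_B\oplus F'_Z\bmod p^{\kappa+1}$, with $F_Z'$ and $p(F_Z')^{-1}$ integral. Then its generic fiber is a $\kappa$-deformation. Indeed, a change of basis of $Z$ makes the Hodge filtration of $F'_Z$ constant, and then we take $v=F'F^{-1}$.

\subsection{Families of nodal curves}

Consider a generically smooth family of nodal curves over $k[[t_1,\dots,t_n]]$. Let $\cG$ be the quotient of the formal group of its $\mathrm{Pic}^0$ by the multiplicative part. This is a principally polarized $p$-divisible group over the base; see \cite[Chapter~II]{FC}. Its closed fiber is local-local. At every geometric point, $\cG$ has the same local-local part as the Jacobian of the normalized fiber. Its Hodge bundle $\omega_\cG$ is a Cartier-stable direct summand of the module of relative dualizing forms. We regard Kodaira--Spencer classes as bilinear forms on $\omega_\cG$.

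Near a node $xy=t$, a section of $\omega_\cG$ has the form
\begin{equation}\label{Enode}
\varphi=\bigl(x\varphi_1(x)-y\varphi_2(y)\bigr)\,dx/x .
\end{equation}
Indeed, the constant terms of a basis of $\omega_\cG$ vanish at the closed point. By Cartier stability they are linear combinations of their own $p$-th powers, so they are zero.

We also smooth nodes over a fixed curve. Let $Y\to C$ be a finite separable cover of smooth curves, with $Y$ possibly disconnected. Glue disjoint pairs $\{Q,Q'\}$ of unramified points having the same image. If $z$ is a local coordinate on $C$, the node is $k[[z]][x]/(x^2-zx)$. Deform it to $x^2-zx+t=0$, and keep the cover constant elsewhere. By formal patching \cite{HS}, this gives a family of finite flat covers of $C$. The equation is symmetric in $x$ and $y=z-x$, so the construction allows automorphisms over $C$ that exchange the branches.

The following are forms of the variational formulas of Fay and Rauch; see \cite{Fay}.

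\begin{lemma}\label{Lnodes}
\begin{enumerate}
\item At a node with branches $Q,Q'$, the Kodaira--Spencer class of the usual plumbing parameter is, up to sign, the \emph{node functional}
\[\varphi\varphi'\longmapsto\varphi(Q)\varphi'(Q')+\varphi(Q')\varphi'(Q).\]
\item Pull the family back to a discrete valuation ring centered at the closed point. Suppose that $n\in\Sym^2\omega_\cG$ multiplies to the zero quadratic differential. Then its reduction multiplies to zero on each component, and is killed by the functional of each node which is smoothed in the generic fiber.
\item For a node smoothed over $C$ as above, the class of $\partial/\partial t$ at the closed point is, up to sign,
\[(\varphi,\varphi')\longmapsto\Bigl(\frac{\varphi}{dz}(Q)-\frac{\varphi}{dz}(Q')\Bigr)\Bigl(\frac{\varphi'}{dz}(Q)-\frac{\varphi'}{dz}(Q')\Bigr).\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Enode}, the constant term of $\varphi\varphi'/(dx/x)^2$ is $-t(\varphi_1(0)\varphi_2'(0)+\varphi_2(0)\varphi_1'(0))$ modulo $t^2$. This proves (2). It also proves (1), because this constant term is the pairing with $t\,\partial/\partial t$.

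For (3), compute on the generic fiber. The lift of $\partial/\partial t$ that fixes $z$ has polar part $-(x-y)^{-1}\partial/\partial x$. So, up to sign, the pairing is the total residue along $x^2=t$ of
\[
(x\varphi_1-y\varphi_2)(x\varphi'_1-y\varphi'_2)\,\frac{dx}{x(x^2-t)} .
\]
Since $y\equiv x$ modulo $x^2-t$, this is the coefficient of $x$ in $x(\varphi_1-\varphi_2)(\varphi_1'-\varphi_2')$ modulo $x^2-t$. Now specialize to the closed point. The computation is valid also for $p=2$.
\end{proof}

\section{Merging Dieudonn\'e modules}\label{Slocal}

\subsection{Companion lattices}

Fix $s\ge1$. Let $\pi^s=p$ and $\cO=W[\pi]^s$. Give $\cO$ the automorphism $\varsigma(x_1,\dots,x_s)=(\sigma x_s,x_1,\dots,x_{s-1})$, where $\sigma\pi=\pi$. Let $\fD=\cO[1/p][\Phi^{\pm1}]$ with $\Phi a=\varsigma(a)\Phi$. The \emph{first component} of a $\fD$-module, with $F=\Phi^s$, is an isocrystal when it has finite dimension. For $P=\sum a_i\Phi^i$, put
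\[v_\lambda(P)=\min_i\bigl(v_\pi(a_i)+i\lambda\bigr),\]
where $v_\pi$ is the minimum over the components. Then $v_\lambda(PP')\ge v_\lambda(P)+v_\lambda(P')$. The subring $\cO[\Phi,\pi/\Phi]$ is defined by $v_0\ge0$ and $v_1\ge0$.

Suppose that $P$ has extreme degrees $a$ and $a+n$, that its top coefficient is a unit, and that its coefficient at each vertex of its Newton polygon is a unit times a power of $\pi$. Write $v_\lambda(P)=a\lambda+\sum_{i=1}^n\min(\lambda,\lambda_i)$ with $\lambda_1\le\dots\le\lambda_n$. Let $\Lambda(P)\subset\fD/\fD P$ consist of the $P'$ with degrees in $[a,a+n)$ such that $v_\lambda(P')\ge v_\lambda(P)$ for each $\lambda=\lambda_i$. For such $P'$, this inequality holds for all real $\lambda$.

\begin{lemma}\label{Lcomp}
The first component of $\fD/\fD P$ has the slopes $\lambda_i$, each repeated $s$ times. The first component of $\Lambda(P)$ is a minimal lattice in it.
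\end{lemma}

\begin{proof}
After adjoining a root of $\pi$, put $\mathbf e_i=\pi^{\lambda_1+\dots+\lambda_i}\Phi^{a+n-i}$. Then $\Phi\mathbf e_i=\pi^{\lambda_i}\mathbf e_{i-1}$. The relation $P=0$ writes $\mathbf e_0$ as an integral combination of $\mathbf e_1,\dots,\mathbf e_n$, with unit coefficients at the vertices. On the span of these vectors, $\bigwedge^i\Phi$ is divisible by $\pi^{\lambda_1+\dots+\lambda_i}$. If $i$ is a vertex, the quotient modulo the radical kills every wedge monomial except $\mathbf e_1\wedge\dots\wedge\mathbf e_i$, and this monomial has unit coefficient in its own image. So the quotient is not nilpotent.

Hence the Hodge and Newton polygons of $F$ on the first component of this span both have the slopes $\lambda_i$. By the Hodge--Newton decomposition \cite[Theorem~1.6.1]{Katz}, \cite{Kottwitz}, that component is a direct sum of lattices on which some $p^{-\lambda}F$ is bijective. It therefore defines a split valuation. The intersection of the span with $\fD/\fD P$ is $\Lambda(P)$.
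\end{proof}

\subsection{A method for changing the Newton polygon}

\begin{proposition}\label{Pmerge}
Let $s,c,h,\kappa\ge1$ and $e,e'\ge0$ be integers. Let $\eta,\beta$ be local-local polygons which are $s$-th powers. Suppose that $D=\delta_\eta-\delta_\beta$ satisfies:
\begin{enumerate}
\item[(a)] $D(\lambda)\ge s^2(e+2\kappa+2)$ at each slope $\lambda$ of $\beta$;
\item[(b)] $D(\lambda)\le s^2e'$ and $D(\lambda)\le\frac12sc\min(\lambda,h(1-\lambda))$ on $[0,1]$.
\end{enumerate}
Let $B$ have polygon $\beta$ and minimal height at most $e$. Then $(B,Z_h^{sc})$ has a $\kappa$-deformation whose local-local part has polygon $\eta$ and minimal height at most $e'$.
\end{proposition}

\begin{proof}
Write $\eta=\bar\eta^s$, $\beta=\bar\beta^s$, and $\kappa'=\kappa+1$. Let $P_\beta$ be the product of the $\Phi^{i}-\pi^{j}$ over the simple summands of $\bar\beta$, of slope $j/i$ in lowest terms. Let $n$ be its degree. Define $P_\eta$ in the same way, and put $Q=\Phi^{d(\bar\beta)-d(\bar\eta)}P_\eta$. Then
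\[v_\lambda(Q)-v_\lambda(P_\beta)=D(\lambda)/s\qquad(0\le\lambda\le1).\]
Let $x$ be the generator of $\fD/\fD P_\beta$, and let $\Lambda=\Lambda(P_\beta)$, with first component $\Lambda_1$. By Lemma~\ref{Lcomp}, we may assume that $p^e\Lambda_1\subset B\subset\Lambda_1$.

\emph{Division.} We claim that if $v_\lambda(P')\ge v_\lambda(Q)$ on $[0,1]$, then
\begin{equation}\label{Ediv}
P'=\Sigma P_\beta+R,\qquad \Sigma\in\cO[\Phi,\pi/\Phi],\qquad Rx\in p^{e+2\kappa'}\Lambda,
\end{equation}
where $R$ has degrees in $[0,n)$. Let $\lambda_-\le\lambda_+$ be the extreme slopes of $\beta$. Since $D$ is concave between consecutive slopes of $\beta$, the bound (a) holds on $[\lambda_-,\lambda_+]$.

Divide the terms of $P'$ of degree at least $n$ by $P_\beta$, starting from the top. The top term of $P_\beta$ is dominant for $\lambda\le\lambda_-$. So the quotient $\Sigma_+$, which has nonnegative degrees, satisfies $v_0(\Sigma_+)\ge0$ and $v_{\lambda_-}(\Sigma_+)\ge s(e+2\kappa')$. Divide the terms of negative degree starting from the bottom. The quotient $\Sigma_-$ has negative degrees, and satisfies $v_1(\Sigma_-)\ge0$ and $v_{\lambda_+}(\Sigma_-)\ge s(e+2\kappa')$. By monotonicity in $\lambda$, the sum $\Sigma=\Sigma_++\Sigma_-$ lies in $\cO[\Phi,\pi/\Phi]$. Also $v_\lambda(R)\ge v_\lambda(P_\beta)+s(e+2\kappa')$ on $[\lambda_-,\lambda_+]$. This proves \eqref{Ediv}.

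In particular, write $Q=\Sigma_1P_\beta+R_1$. By (b), applied near $0$ and $1$, the degrees of $\Sigma_1$ lie strictly between $-ch$ and $c$.

\emph{The second summand.} Let $\Psi_1=\Phi-(\pi/\Phi)^h$. Consider the $\cO[\Phi,\pi/\Phi]$-module with generators $y_1,\dots,y_c$ and relations $\Psi_1y_i=[t_0]y_{i+1}$, where $y_{c+1}=0$. It is free over $\cO$ on the $(\pi/\Phi)^jy_i$ with $0\le j\le h$. At $t_0=0$, assigning these the valuations $j/(s(h+1))$ shows that its first component is minimal, hence isomorphic to $Z_h^{sc}$. We first deform to generic $t_0$ and call the result $\cZ$.

The module $\cZ$ is generated by $y=y_1$, with one relation $\Psi y=0$. Here $\Psi$ is monic of degree $c$, its lowest term is a unit times $(\pi/\Phi)^{ch}$, and
\[v_\lambda(\Psi)\ge c\min(\lambda,h(1-\lambda)).\]
A basis of $\cZ$ is $(\pi/\Phi)^{ch}y,\dots,y,\dots,\Phi^{c-1}y$. Replacing its first member by $\Phi^cy$ gives another basis.

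\emph{The deformation.} Take parameters $t,\tau$. Define $\Phi'$ on $\Lambda\oplus\cZ$ by changing $\Phi$ on just two of the basis vectors $x,\dots,\Phi^{n-1}x$ and $(\pi/\Phi)^{ch}y,\dots,\Phi^{c-1}y$:
\begin{align*}
\Phi'(\Phi^{n-1}x)&=\Phi^nx+p^{\kappa'}[t]y,\\
\Phi'(\Phi^{c-1}y)&=\Phi^cy-[\tau]\Sigma_1[t]y-p^{-\kappa'}[\tau]R_1x .
\end{align*}
The off-diagonal blocks of $\Phi'$ send $\Lambda$ into $p^{\kappa'}\cZ$, and $\cZ$ into $p^{e+\kappa'}\Lambda$. Its block $\Phi'_\cZ$ on $\cZ$ is $\Phi$ followed by a unipotent automorphism, so $\pi/\Phi'_\cZ$ is integral. Thus $F'=(\Phi')^s$ preserves $M=B\oplus\cZ_1$, and is congruent there to $F_B\oplus(\Phi'_\cZ)^s$ modulo $p^{\kappa'}$. Its generic fiber is therefore a $\kappa$-deformation.

On the generic fiber, $x$ generates the $\fD$-module defined by $\Phi'$, and $P_\beta x=p^{\kappa'}[t]y$. So $x$ is killed by
\[P=\Psi[t]^{-1}P_\beta+[\tau]Q .\]
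Comparing ranks, the module is $\fD/\fD P$. The two extreme terms of $P$ come from the first summand. By (b), the second summand has strictly smaller $v_\lambda$ for $0<\lambda<1$. Hence $v_\lambda(P)=v_\lambda(Q)$ on $[0,1]$, and Lemma~\ref{Lcomp} applies to $P$. It shows that the local-local polygon of $(M,F')$ is $\eta$.

Finally, \eqref{Ediv} gives $\Lambda(P)\subset p^{e+2\kappa'}\Lambda\oplus p^{\kappa'}\cZ$, so $\Lambda(P)_1\subset p^{\kappa'}M$. Conversely, each element of $\Lambda\oplus\cZ$ is $P'x$ for some $P'$ with degrees in $[-ch,n+c)$ and $v_\lambda(P')\ge v_\lambda(P_\beta)-s\kappa'$ on $[0,1]$. By (b), $M\subset p^{-\kappa'-e'}\Lambda(P)_1$. So the minimal height is at most $e'$.

If $B=0$, the same proof applies with $P_\beta=1$ and $R=0$, defining $x=p^{\kappa'}[t]y$.
\end{proof}

\subsection{Approximation by powers}

\begin{lemma}\label{Lround}
Let $\eta$ be local-local, with steepnesses in $[1/r_-,r_+]$. Let $a\ge1$ be an integer, and let $u,w\ge a$ satisfy $u^2\ge aw$. Then there is a local-local $a$-th power $\beta$, with steepnesses in $[1/(r_-+1),r_++1]$, such that
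\[0\le\delta_\eta-\delta_\beta\le w+2u\ \text{ on }[0,1],\qquad \delta_\eta-\delta_\beta\ge w-2u\ \text{ at the slopes of }\beta .\]
\end{lemma}

\begin{proof}
Let $\cP_0=\cP_\eta-(w,w)$. Let $\cP_1$ be the convex hull of $\cP_0\cap a\ZZ_{\ge0}^2$, and let $\delta_1$ be its function. Clearly $\delta_1\ge\delta_\eta-w$. Given $z\in\cP_\eta$, round $z-(w,w)$ up to $a\ZZ^2_{\ge0}$. The result lies in $\cP_1$, and its coordinates are at most those of $z$. So $\delta_1\le\delta_\eta$.

Obtain $\beta$ by discarding the edges of $\cP_1$ contained in the strip $x\le u$ or in the strip $y\le u$. This lowers $\delta_1$ by at most $2u$, which proves the first estimate.

Let $\lambda$ be the slope of a remaining edge. Let $z\in\cP_0$ minimize $\lambda x+(1-\lambda)y$, with value $\delta_\eta(\lambda)-w=\delta_1(\lambda)-\gamma$. It suffices to show that $\gamma\le2u$. If $z$ is in the first quadrant, rounding up gives $\gamma\le a$. Its coordinates are not both negative, since $\cP_1$ has an edge. By symmetry, suppose its first coordinate is in $[-w,0)$. Start at a point of the edge with $x\ge u$ and move the fraction $u/(u+w)$ of the way to $z$. The point reached lies in $\cP_0$ and in the first quadrant. Rounding it up gives $\gamma u/(u+w)\le a$, so $\gamma\le2u$.

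For the steepness, let $(0,y_1)$ be the last vertex of $\cP_1$ and let $(x,y)$ be another vertex. Then $x\ge a$ and $(0,y+r_+x)\in\cP_0$. Thus $y_1\le y+r_+x+a\le y+(r_++1)x$. The other bound is symmetric.
\end{proof}

For $m\ge2$, let $J=J(m)$ be the least positive integer with $2^{2^{J-1}}\ge m$. Thus $J=O(\log\log m)$.

\begin{proposition}\label{Pdescent}
Let $e\ge0$ and $\kappa,h\ge1$. Put $x=e+2\kappa+5J+8$. Let $\eta$ be local-local, with steepnesses in $[1/r_-,r_+]$. Suppose that
\[x^2\le m,\qquad r_-+J+2\le m,\qquad 1+\min(r_++J+1,d(\eta))\le m^2h .\]
Then there is a local-local polygon $\eta'$ such that:
\begin{enumerate}
\item $\delta_{\eta'}\le\delta_\eta/m$, and the steepnesses of $\eta'$ lie in $[1/(r_-+J+1),r_++J+1]$;
\item if $B$ has polygon $(\eta')^m$ and minimal height at most $e$, and $c\ge m^8$, then $(B,Z_h^c)$ has a $\kappa$-deformation whose local-local part has polygon $\eta$ and minimal height at most $x^2$.
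\end{enumerate}
\end{proposition}

\begin{proof}
Put $s_0=1$, $s_j=2^{2^{j-1}}$ for $1\le j\le J$, and $s_{J+1}=ms_J$. For $j\le J$ we have $s_j\le m^2$, $s_j\mid s_{j+1}$, and $s_{j+1}\le2s_j^2$. Put $x_j=x-5j$. Starting with $\beta_0=\eta$, obtain $\beta_{j+1}$ from $\beta_j$ by Lemma~\ref{Lround}, with
\[a=s_{j+1},\qquad w=s_j^2(x_{j+1}+3)^2,\qquad u=2s_j^2(x_{j+1}+3).\]
Define $\eta'$ by $\beta_{J+1}=(\eta')^m$. Then (1) holds.

Since $x_{j+1}\ge2\kappa+3$, we have
\[w-2u\ge s_j^2(x_{j+1}^2+2\kappa+2),\qquad w+2u\le s_j^2x_j^2\le m^5.\]
All slopes of all the $\beta_j$ lie in $[1/m,1-1/(m^2h)]$, because a steepness of $\beta_j$ is also at most $d(\beta_j)\le d(\eta)$. The functions $\delta_{\beta_j}$ are linear on each side of this interval. Hence
\[\delta_{\beta_j}-\delta_{\beta_{j+1}}\le m^7\min(\lambda,h(1-\lambda)).\]
Now apply Proposition~\ref{Pmerge} for $j=J,\dots,0$, with $s=s_j$. It passes from polygon $\beta_{j+1}$ and minimal height at most $x_{j+1}^2$ to polygon $\beta_j$ and minimal height at most $x_j^2$. Each application uses at most $3m^7$ copies of $Z_h$, and $3(J+1)\le m$. Deform the unused copies to slopes $0$ and $1$.
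\end{proof}

\section{Copying and merging on curves}\label{Scovers}

\subsection{The covering groups}

\begin{notation}\label{Ngroups}
Fix $b\in\{3,5\}$ different from $p$. By Zsigmondy's theorem, there is a prime $\ell$ modulo which $p$ has order $b$. Let $\Delta=\ZZ/\ell\rtimes\ZZ/b$, where $\ZZ/b$ acts through powers of $p$, and let $\iota$ generate $\ZZ/\ell$. The group $\Delta$ acts on $V=\ZZ_p[\zeta_\ell]$ by multiplication and Galois conjugation. This representation has rank $b$ and is absolutely irreducible, and $V^{\ZZ/b}$ has rank $1$. Since $b$ is odd, $\iota$ has no common eigenvalue on $V$ and $V^\vee$.

For $f$ prime to $b$, let $q=p^{bf}$ and $T=T_f=\FF_q^*\rtimes\mathrm{Gal}(\FF_q/\FF_{p^f})$. This group has order prime to $p$ and surjects onto $\Delta$, so it acts on $V$. The element $\jmath=-1\in\FF_q^*$ is central and acts trivially on $V$. For $r\ge1$, put
\[U=\FF_q^r,\qquad\Gamma=U\rtimes T,\qquad L=(\ZZ_p[U]\otimes V)^T,\qquad\cR=(\ZZ_p[U]\otimes\End V)^T.\]
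The lattice $L$ has rank $m=(q^r-1)/(q-1)$. The ring $\cR=\End_\Gamma(\ZZ_p[U]\otimes V)$ acts on $L$. Let $\cI$ be the kernel of the augmentation $\aug:\cR\to\End_T(V)=\ZZ_p$.
\end{notation}

\begin{lemma}\label{Lideal}
\begin{enumerate}
\item $\cI^j\subset p^{jf-brf}\cR$ for all $j\ge1$.
\item If $r=1$, then $\cI$ acts on $L\cong\ZZ_p$ through $p^f\ZZ_p$, and the element $q-\sum_{a\in U}[a]\in\cI$ acts as $q$.
\item Let $B$ have minimal height at most $e$, and let $f\ge2e+2$. For $u\in1+\cI\otimes\End(B)$, the module $(L\otimes B,uF)$ has the same polygon as $B^m$. Its minimal height is at most $e+2br(e+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=\sum[a]\otimes X_a\in\cI$ and let $\psi$ be a character of $U$. Then $\psi(X)=\sum(\psi(a)-1)X_a$. Diagonalize the action of $\FF_q^*$ on $W\otimes\End V$. The entries of $\psi(X)$ become integral combinations of sums $\sum_{t\in\FF_q^*}(\psi(ta)-1)\chi(t)$ with $\chi^\ell=1$. Such a sum is $0$, $-q$, or a Gauss sum.

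By the Hasse--Davenport relation, the Gauss sum is a unit times the $f$-th power of a Gauss sum over $\FF_{p^b}$. The latter is a non-unit. It lies in $W$, since its character is trivial on $\FF_p^*$. So $p^f$ divides $\psi(X)$, and Fourier inversion on $U$ gives (1). Part (2) follows by letting $j\to\infty$, and from $V^T=0$.

For (3), let $L'=\sum_{j\ge0}p^{-j(e+1)}\cI^jL$. By (1), the terms with $j\ge2br$ lie in $L$. So $L\subset L'\subset p^{-2br(e+1)}L$. On $L'\otimes B$ we have $u\equiv1\bmod p^{e+1}$. Apply Lemma~\ref{Lrigid} to this module.
\end{proof}

\subsection{The construction}

Let $H$ be a finite group of order prime to $p$. Let $\rho$ run through a set of distinct absolutely irreducible $\ZZ_p[H]$-lattices which is disjoint from the set of their duals. Suppose that $T\times\Delta\times H$ acts faithfully on a smooth curve $X$. Suppose that $M(X)=M^+\oplus M^-$, where $M^-$ is dual to
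\[M^+=\bigoplus_\rho V\otimes\rho\otimes(B_\rho\oplus Z_\rho).\]
Here $T$ acts on the factor $V$. The group $\Delta$ acts trivially on $B_\rho$, and $Z_\rho$ is $V$-isotypic for $\Delta$.

Call the summands $V\otimes\rho\otimes B_\rho$ \emph{rigid blocks} and the summands $V\otimes\rho\otimes Z_\rho$ \emph{free blocks}. For a block $i$, let $\omega_i^+$ and $\omega_i^-$ be the Hodge subspaces of the block and of its dual. Let $\Pi$ be a set of ordered pairs of blocks. Assume that $\Pi$ contains no pair of rigid blocks, and contains every other pair whose two members have the same $\rho$. Assume that multiplication into $H^0(X,\Omega_X^{\otimes2})$ is injective on
\[\cN=\bigoplus_{(i,j)\in\Pi}\omega_i^+\otimes\omega_j^- .\]

\begin{proposition}\label{Pstep}
In this situation, suppose that each $B_\rho$ has minimal height at most $e$ and that $f\ge2e+2$. In each of the two cases below, there is a smooth curve $X'$ with a faithful action of $H$ such that $M(X')$ is the sum of $\bigoplus\rho\otimes M'_\rho$ and its dual.
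\begin{enumerate}
\item[(A)] \emph{(Copying.)} Suppose that for each $\rho$ either $B_\rho=0$ or $Z_\rho=0$. If $B_\rho=0$, then $M'_\rho\cong Z_\rho^m$. Otherwise $M'_\rho$ has the polygon of $B_\rho^m$ and minimal height at most $e+2br(e+1)$.
\item[(B)] \emph{(Merging.)} Suppose that $r=1$. Then $M'_\rho$ is the local-local part of any prescribed $bf$-deformation of $(B_\rho,Z_\rho)$.
\end{enumerate}
In both cases,
\begin{equation}\label{Egenus}
g(X')\le|U|\,g(X)+2|U|^3|T||H|(1+\dim\cN).
\end{equation}
Furthermore, multiplication on $X'$ is injective on the sum of the $\omega^+_\rho\otimes\omega^-_{\rho'}$ over those $(\rho,\rho')$ for which all corresponding pairs of nonzero blocks of $X$ lie in $\Pi$.
\end{proposition}

\begin{proof}
Let $C=X/\langle\jmath,\iota\rangle$. Then $M(C)$ consists of the rigid blocks and their duals. The group $\Gamma\times H$ acts on $U\times X$, compatibly with the map to $C$. Let $O(a,\gamma,Q)$ be the orbit of the pair $\{(0,Q),(a,\gamma Q)\}$, where $\gamma\in\{\jmath,\iota\}$, and $a\ne0$ if $\gamma=\jmath$. We only use general points $Q$, in distinct orbits of $T\times\Delta\times H$.

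The pairs in an orbit are disjoint. When $\gamma=\jmath$, the involution $x\mapsto a-x$ in $\Gamma$ exchanges the two points of the given pair. We will glue finitely many such orbits and smooth them equivariantly over $C$, with one parameter for each orbit. The group $\cG$ of the resulting family is $\cG^+\oplus\cG^-$, and the closed fiber of $\cG^+$ has Dieudonn\'e module $\ZZ_p[U]\otimes M^+$.

\emph{Step 1: the deformation space.} Pullback and norm give maps in both directions between $\cG^+$ and the corresponding constant group of $C$. Let $\mathcal D$ be the formal scheme of deformations of the closed fiber of $\cG^+$ together with its $\Gamma\times H$-action and these two maps.

By Grothendieck--Messing theory, a tangent vector to $\mathcal D$ is an invariant bilinear form $\theta$ on $(k[U]\otimes\omega^+)\times(k[U]\otimes\omega^-)$ satisfying the following condition. Put $\theta_a(\varphi,\varphi')=\theta([0]\varphi,[a]\varphi')$ and $\aug\theta=\sum_a\theta_a$. Then $\aug\theta$ must vanish when either argument is in a rigid block. The form $\theta$ is determined by $\aug\theta$ and by one $\theta_a$ for each $T$-orbit of nonzero $a$. It is block diagonal with respect to $\rho$.

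Let $E$ be the subspace on which $\aug\theta$ and all the $\theta_a|_\cN$ vanish. By the assumption on $\Pi$, it consists of the forms with augmentation zero which are supported on the rigid blocks. So $E$ has a basis represented by elements
\[X_1,\dots,X_n\in\bigoplus_\rho\cI\otimes\End(B_\rho).\]

\emph{Step 2: nodes which supply the other directions.} Let $\ev_Q(\varphi\otimes\varphi')=\varphi(Q)\varphi'(Q)$. By hypothesis, the $\ev_Q$ span the dual of $\cN$ as $Q$ ranges over any dense open set. Lemma~\ref{Lnodes}(3) gives the following tangent vectors, up to sign.
\begin{itemize}
\item For $O(a,\jmath,Q)$: we have $\aug\theta=0$, and $\theta_{a'}=0$ for nonzero $a'\notin Ta$. The form $\theta_a$ is the sum of the translates of $\ev_Q$ under $T_a\times H$, where $T_a$ is the stabilizer of $a$.
\item For $O(0,\iota,Q)$: we have $\theta_a=0$ for $a\ne0$. The form $\aug\theta$ is the sum of the translates of $\ev_Q\circ((1-\iota)\otimes(1-\iota))$ under $T\times H$.
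\end{itemize}
The order of $T\times H$ is prime to $p$, and $1-\iota$ is invertible on the free blocks. Hence these vectors span the tangent space of $\mathcal D$ modulo $E$. Choose orbits giving a basis of this quotient, with parameters $t_1,\dots,t_l$. Then $l\le|U|\dim\cN$.

\emph{Step 3: nodes which preserve injectivity.} Write an element of $k[U]\otimes k[U]\otimes\cN$ as $(n_{a,a'})$. The node functional of $\{(a,Q),(a',\gamma Q)\}$ sends it to
\[\ev_Q\bigl((1\otimes\gamma)n_{a,a'}+(\gamma\otimes1)n_{a',a}\bigr).\]
Let $a\ne a'$, and suppose this vanishes for general $Q$ and for both choices of $\gamma$. Then $n_{a',a}=-n_{a,a'}$ and $(1\otimes\iota-\iota\otimes1)n_{a,a'}=0$. This operator is invertible on $\cN$, by Notation~\ref{Ngroups} and because $\Pi$ has no pair of rigid blocks. So $n_{a,a'}=0$.

We can therefore choose at most $|U|^2\dim\cN$ further orbits such that the vanishing of their node functionals forces $n_{a,a'}=0$ for all $a\ne a'$. Add at most $|U|$ more orbits to join all the copies of $X$. Give all the orbits of this step the same parameter $\tau$. We now have a family of curves $Y$ over $k[[t_1,\dots,t_l,\tau]]$, and a map from its base to $\mathcal D$.

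\emph{Step 4: a family with the required Dieudonn\'e modules.} Take new parameters $a_1,\dots,a_n$, and put $u_0=1+\sum[a_i]X_i$. In case (A), let $u=u_0$. By Lemma~\ref{Lideal}(3), the $T$-invariants of $(\ZZ_p[U]\otimes M^+,uF)$ have the form stated in (A) at every geometric point.

In case (B), we define $u$ for each $\rho$. Let $v$ over $k[[\tau]]$ give the prescribed deformation. After adjoining a $p$-power root of $\tau$, write $v=w+qv_1$ with $w=1\oplus v_Z$, $w(0)=1$, and $v_1(0)=0$. By Lemmas~\ref{Lideal}(2) and~\ref{Lrigid}, over the perfection of $k[[a_1,\dots,a_n]]$ we have $u_0F=\gamma_0F\gamma_0^{-1}$ on $L\otimes B_\rho=B_\rho$, for an automorphism $\gamma_0$ of $B_\rho$. Choose an automorphism $\gamma_1$, defined after adjoining finitely many $p$-power roots of the $a_i$, which agrees with $\gamma_0$ modulo a large power of $p$. Extend both by the identity on $Z_\rho$. Put
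\[u=\Bigl(w+\Bigl(q-\sum_{a\in U}[a]\Bigr)\otimes\gamma_1v_1\gamma_1^{-1}\Bigr)u_0 .\]
On the $T$-invariants, $uF=\gamma_1v\gamma_1^{-1}\gamma_0F\gamma_0^{-1}$. This agrees with $\gamma_0vF\gamma_0^{-1}$ to high $p$-adic precision. So it is the prescribed deformation at every geometric point with $\tau\ne0$.

In both cases, $u$ is equivariant, its augmentation has the form $1\oplus v_Z$, and $u=u_0$ when $\tau=0$. Thus $u$ defines a map to $\mathcal D$ from the formal spectrum of $k[[a_i^{1/p^N},\tau^{1/p^N}]]$, for some $N$.

\emph{Step 5: intersecting the two families.} The embedding dimension of $\mathcal D$ is $l+n$. So the locus where the two maps to $\mathcal D$ agree is cut out by $l+n$ equations in the ring $k[[t_j,a_i^{1/p^N},\tau^{1/p^N}]]$, which has dimension $l+n+1$. At $\tau=0$, the equations are power series in the $t_j$ and $a_i$ with independent linear terms, by Step 2. So the locus has positive dimension and meets $\tau=0$ only at the closed point. It therefore has a $k[[z]]$-point with $\tau\ne0$.

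The geometric generic fiber of $Y$ along this point is irreducible, since the nodes of Step 3 are smoothed. Let $X'$ be the quotient of its normalization by $T$. By Step 4, $M(X')$ is as stated. There are at most $2|U|^2(1+\dim\cN)$ orbits of nodes, each of size at most $|U||T||H|$. This gives \eqref{Egenus}.

For the last assertion, consider the corresponding sum of products of $H$-isotypic parts of $\omega_\cG$ over $k[[z]]$. Its reduction lies in $k[U]\otimes k[U]\otimes\cN$. If multiplication had a kernel, some element of the kernel would have nonzero reduction $(n_{a,a'})$. By Lemma~\ref{Lnodes}(2) and Step 3, $n_{a,a'}=0$ for $a\ne a'$. Also $n_{a,a}$ multiplies to zero on the $a$-th copy of $X$, so $n_{a,a}=0$. This is a contradiction.
\end{proof}

\section{Applications}\label{Sapp}

\subsection{The first and last curves}

\begin{lemma}\label{Lfirst}
Let $H$ be nontrivial, let $H$ and the $\rho$ be as in Section~\ref{Scovers}, and let $c\ge1$. There is a smooth curve $X$ of genus at most $3|H|^2c^2$, with a faithful action of $H$, such that $M(X)$ is the sum of $M^+=\bigoplus\rho\otimes Z_1^c$ and its dual, and multiplication is injective on $\omega^+\otimes\omega^-$.
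\end{lemma}

\begin{proof}
Take copies of a supersingular elliptic curve $E$ indexed by $H\times\{1,\dots,c\}$. For each $H$-orbit of ordered pairs of distinct copies, join them by two free orbits of nodes, a first and a second. Deform the components and smooth the nodes equivariantly. By Lemma~\ref{Lnodes}(1), the moduli of the components and the first orbits span the invariant symmetric forms on $\omega_\cG$. These forms are the tangent space of the equivariant polarized deformation space of the $p$-divisible group, which is smooth since $p\nmid|H|$. So every $k[[\tau]]$-point of that space comes from a family of curves in which the second orbits have parameter $\tau$.

The lattice $\ZZ_p[H]$, with its standard form, is the orthogonal sum of $\bigoplus(\rho\oplus\rho^\vee)$ and a complement. Decompose $\ZZ_p[H]\otimes E[p^\infty]^c$ accordingly. Keep the first summand constant. Deform the second using a generically ordinary deformation of $E$. Let $X$ be the normalization of the generic fiber of the corresponding family of curves. By Lemma~\ref{Lnodes}(2), multiplication is injective on all of $\Sym^2\omega_\cG$: the components detect the squares, and the second orbits detect the mixed terms.
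\end{proof}

\begin{lemma}\label{Llast}
Let $C$ be a smooth curve of genus $g_1$, let $o\in\{0,1\}$, and let $g\ge5g_1+2$. There is a smooth curve of genus $g$ whose local-local polygon is that of $C$ plus $ss^o$.
\end{lemma}

\begin{proof}
Choose $n\in\{2,3\}$ prime to $p$. Join $n$ copies of $C$ in a chain and smooth the nodes over $C$. This gives a connected cover $C_1\to C$ of genus at most $3g_1$, whose Prym variety has dimension at most $2g_1$. Since $p\nmid n$, the $p$-divisible group of the Prym variety is a direct summand of that of the Jacobian.

Gluing two points of a general fiber and smoothing over $C$ raises the genus by $1$. It does not raise the $a$-number of the Prym variety. If that $a$-number is positive, we can lower it as follows. Take a nonzero form $\varphi$ of trace zero killed by the Cartier operator. It is not constant on a general fiber, so we can glue points at which its values differ. Then $\langle\nabla_{\partial/\partial t}\varphi,\varphi\rangle\ne0$ by Lemma~\ref{Lnodes}(3). If the $a$-number were constant, $\varphi$ would extend to a form killed by the Cartier operator. The pairing would then vanish, since the kernel of Verschiebung on $H^1_{\rm dR}$ is horizontal and isotropic. So there are covers with ordinary Prym variety in every genus at least $5g_1$. This settles $o=0$.

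For $o=1$, take such a cover $C_1$ of genus $g-2$. Degenerate $C$ to $C\cup\mathbb P^1$ by blowing up a general point at $t=0$. Cover the component $C$ by $C_1$. Cover $\mathbb P^1$ by $n-2$ lines and an elliptic double cover $E_{t'}$, all unramified over the node, where $E_{t'}$ is the universal deformation of a supersingular elliptic curve. By patching, this cover extends over $k[[t,t']]$. For $t\ne0$, it is a smooth cover of $C$ of genus $g$. The Prym summand of $\cG$ has height $2$, and its Hasse invariant is a nonzero non-unit modulo $t$. So it vanishes at a point with $t\ne0$, which gives the required curve.
\end{proof}

\subsection{Newton polygons of large $p$-rank}

\begin{theorem}\label{Tmain}
For every prime $p$ and every integer $K\ge1$ there is a constant $C$ with the following property. If $n\ge1$ and $g\ge Cn^{1+33/K}$, then every symmetric Newton polygon in dimension $g$ with $p$-rank at least $g-n$ occurs on $\cM_g$.
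\end{theorem}

\begin{proof}
The local-local part of the polygon is $\eta\oplus\eta^\vee\oplus ss^o$. Here $o\in\{0,1\}$, and $\eta$ has at most $n$ slopes, all in $[1/2,1)$. By Lemma~\ref{Llast}, it suffices to find a curve of genus $O(n^{1+33/K})$ with local-local polygon $\eta\oplus\eta^\vee$. Implied constants depend only on $p$ and $K$.

\emph{Parameters.} Let $r=2K+2$. For $f$ prime to $b$, put $q=p^{bf}$, $m=(q^r-1)/(q-1)$, and $J=J(m)$. Put $e_0=0$. For $1\le i\le K$, define
\[e_i'=e_{i-1}+2br(e_{i-1}+1),\qquad e_i=(e'_i+2bf_i+5J+8)^2,\]
where $f_i$ is the least integer prime to $b$ with $f_i\ge2e_i'+2$. These numbers are bounded by a fixed power of $\log\log m$, whereas $f$ has the order of $\log m$. So for large $f$ we have $f\ge2e_i+2$, $f\ge f_i$, and $e_i\le m$. We take $f$ larger than a bound depending only on $p$ and $K$, and otherwise as small as possible subject to $m^K>n$. Then $m^K=O(n)$.

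\emph{Polygons.} For $1\le\alpha\le K$, let $\eta_{\alpha,K}$ be the part of $\eta$ with steepness in $[m^{\alpha-1},m^\alpha)$. Then $\eta=\bigoplus_\alpha\eta_{\alpha,K}$. Put
\[h_{\alpha,i}=\lfloor m/2\rfloor^{\min(\alpha,i)-1}.\]
For $i=K,\dots,1$, let $\eta_{\alpha,i-1}$ be the polygon that Proposition~\ref{Pdescent} associates with $\eta_{\alpha,i}$, for $e=e_i'$, $\kappa=bf_i$, and $h=h_{\alpha,i}$. By descending induction,
\begin{equation}\label{Esize}
c(\eta_{\alpha,i})<m^{i-\alpha+1},\qquad d(\eta_{\alpha,i})<m^i,
\end{equation}
and one may take $r_-=1+(K-i)(J+1)$ and $r_+=m^\alpha+(K-i)(J+1)$. So the hypotheses of that proposition hold for large $f$. By \eqref{Esize}, $\eta_{\alpha,0}$ is empty.

\emph{Groups.} There will be $2K$ steps. Step $2i-1$ is a copying step, with $T^{(2i-1)}=T_f$ and $U=\FF_q^r$. Step $2i$ is a merging step, with $T^{(2i)}=T_{f_i}$ and $U=\FF_{p^{bf_i}}$. Let the $\Delta^{(l)}$ be copies of $\Delta$. For $0\le\nu\le2K$, put
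\[H_\nu=\Delta^K\times\prod_{\nu<l\le2K}\bigl(T^{(l)}\times\Delta^{(l)}\bigr).\]
For large $f$, we have $|H_0|\le m$ and $q^{2K}\le m$.

The $\alpha$-th \emph{working representation} of $H_\nu$ is the tensor product of the representations $V$ of the $\alpha$-th factor of $\Delta^K$ and of all the $T^{(l)}$. For $\nu<2j\le2K$, the $(\alpha,j)$-th \emph{spare representation} is its tensor product with the representations $V$ of the $\Delta^{(l)}$ for $\nu<l\le2j$. These representations are distinct and absolutely irreducible, and their set is disjoint from the set of their duals. Let $\Pi_\nu$ consist of the pairs of these representations which have the same $\alpha$ and are not both working.

\emph{Curves.} We construct smooth curves $X_\nu$ with faithful actions of $H_\nu$ such that:
\begin{enumerate}
\item only the above representations and their duals appear in $M(X_\nu)$;
\item multiplication is injective on the space $\cN_\nu$ defined by $\Pi_\nu$;
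\item if $\nu=2i$, then the multiplicity module of the $\alpha$-th working representation has polygon $\eta_{\alpha,i}$ and minimal height at most $e_i$, and that of each $(\alpha,j)$-th spare representation is $Z_{h}^{m^7}$ with $h=h_{\alpha,i+1}$.
\end{enumerate}
Lemma~\ref{Lfirst} gives $X_0$, with $g(X_0)\le m^{17}$.

To pass from $X_{\nu-1}$ to $X_\nu$, apply Proposition~\ref{Pstep} to $H_{\nu-1}=T^{(\nu)}\times\Delta^{(\nu)}\times H_\nu$. The rigid blocks are the working ones, and the free blocks are the spare ones. Distinct blocks give distinct representations $\rho$ of $H_\nu$, with one exception: for $\nu=2i$, the $(\alpha,i)$-th spare block and the $\alpha$-th working block give the same $\rho$. Thus $\Pi_{\nu-1}$ satisfies the hypothesis of the proposition. Each pair in $\Pi_\nu$ involves a representation that comes only from a free block, so (2) is inherited.

For $\nu=2i-1$, use case (A). The working module acquires the polygon $\eta_{\alpha,i-1}^m$, with minimal height at most $e_i'$. Each spare module becomes $Z_h^{bm^8}$, with $h=h_{\alpha,i}$.

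For $\nu=2i$, use case (B). Each $Z_\rho$ is now $Z_h^{b^2m^8}$. For the working representation, prescribe the deformation given by Proposition~\ref{Pdescent}(2). For a later spare representation, note that $Z_h^m$ has a deformation with local-local part $Z_{h'}$, where $h'=h_{\alpha,i+1}\le mh/2$. This is Proposition~\ref{Pmerge} with $B=0$ and $s=1$. Apply it to $m^7$ disjoint summands, and deform the rest to slopes $0$ and $1$. This gives (3).

\emph{The genus.} For a block $\rho\otimes M$, we have $\dim\omega^+=\mathrm{rk}(\rho)\,d(M)$ and $\dim\omega^-=\mathrm{rk}(\rho)\,c(M)$. Also $\mathrm{rk}(\rho)^2\le|H_0|\le m$. Consider the input of step $2i-1$ or step $2i$. Its working modules satisfy the bounds \eqref{Esize}. Its spare modules satisfy $c\le m^9$ and $d\le m^{9+\min(\alpha,i)}$. So each pair in $\Pi$ contributes at most $m^{i+19}$ to $\dim\cN$, and $1+\dim\cN\le m^{i+21}$.

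We have $|U|\le qm\le m^2$ in a copying step, and $|U|\le q$ in a merging step. So \eqref{Egenus} gives
\[g(X_{2i})\le q^2m\,g(X_{2i-2})+m^{i+31}.\]
Therefore
\[g(X_{2K})\le(K+1)q^{2K}m^{K+31}\le m^{K+33}=O(n^{1+33/K}).\]

No spare representations remain on $X_{2K}$. Since $V^{\ZZ/b}$ has rank $1$, the quotient of $X_{2K}$ by $(\ZZ/b)^K\subset\Delta^K$ has local-local polygon $\bigoplus_\alpha(\eta_{\alpha,K}\oplus\eta_{\alpha,K}^\vee)=\eta\oplus\eta^\vee$, as required.
\end{proof}

Taking $K\ge33/\varepsilon$ gives the first statement of Theorem~\ref{Tintro}. For the second, we may assume $\varepsilon<1$. If $n\le g^{1-\varepsilon}$, then $Cn^{1+\varepsilon}\le Cg^{1-\varepsilon^2}\le g$ for large $g$.

\begin{remark}\label{Rlimits}
The natural next statement is that, for some $c_p>0$, every symmetric Newton polygon with $p$-rank at least $(1-c_p)g$ occurs on $\cM_g$. The method does not reach it. With a bounded number of steps, the construction loses a power of $m$, and each additional step loses at least a constant factor. The curves constructed here also have a large ordinary part, so the method says nothing about polygons of $p$-rank $0$.
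\end{remark}

\end{document}
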